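\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\bC}{{\mathbf C}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bR}{{\mathbf R}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gr}{Gr}
\def\eps{\epsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{subs}[thm]{}

\title[The Strong Monodromy Conjecture for families of arrangements]{The Strong Monodromy Conjecture for One-Parameter Families of Hyperplane Arrangements}
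\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The sharpest form of the Monodromy Conjecture predicts that the product of the local topological zeta function of a hypersurface with its Bernstein-Sato polynomial has no poles. We prove this, in every dimension, for hypersurfaces swept out by a one-parameter family of hyperplane arrangements, provided that the fiber through the origin is either transversal to the hypersurface or contained in it. The hyperplanes may collide, and they may be permuted by monodromy. This class contains all hyperplane arrangements and all plane curves. The proof rests on a divisibility property of the Bernstein-Sato polynomial of an arbitrary hypersurface, given by skeleta of pluricanonical forms.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a non-constant polynomial on $\bC^d$ vanishing at the origin. Choose a log resolution $\pi:Y\ra\bC^d$ of $f^{-1}(0)$, and write ${\rm div}(f\circ\pi)=\sum a_iE_i$ and $K_{Y/\bC^d}=\sum k_iE_i$. For a set of indices $I$, let $E_I^\circ$ be the set of points that lie on $E_i$ exactly for $i\in I$. J.~Denef and F.~Loeser \cite{DL} introduced the {\it local topological zeta function}
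\begin{equation}\label{eqZeta}
Z_{top,f}(s):=\sum_{I}\chi(E_I^\circ\cap\pi^{-1}(0))\prod_{i\in I}\frac{1}{a_is+k_i+1},
\end{equation}
and proved that it depends only on $f$.

The {\it Bernstein-Sato polynomial} $b_f(s)$ is the monic generator of the ideal of those $b(s)$ for which
\begin{equation}\label{eqB}
b(s)f^s=P\bullet f^{s+1},
\end{equation}
with $P$ an algebraic differential operator depending polynomially on $s$. If $P$ need only be defined near the origin, one gets the local $b$-function $b_{f,0}(s)$, which divides $b_f(s)$.

\begin{conj}\label{conjMon} ${\rm (}$\cite{DL}, see also \cite{MTV}${\rm )}$ Let $c$ be a pole of order $k$ of $Z_{top,f}(s)$. Then
\begin{enumerate}
\item[(a)] $\exp(2\pi ic)$ is an eigenvalue of the Milnor monodromy of $f$ at some point of $f^{-1}(0)$;
\item[(b)] $c$ is a root of $b_f(s)$;
\item[(c)] $c$ is a root of $b_{f,0}(s)$ of multiplicity at least $k$.
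\end{enumerate}
\end{conj}

Part (c) implies (b), and (b) implies (a) by \cite{Ka,Mal}. For hyperplane arrangements, N.~Budur, M.~Musta\c{t}\u{a} and Z.~Teitler \cite{BMT} proved (a) and reduced (b) to their $n/d$-conjecture. After partial results, such as \cite{BSY,Wa}, the latter was proved by D.~Davis and R.~Yang \cite{DY} and by L.~Wu \cite{Wu}. For plane curves, Conjecture~\ref{conjMon} is a theorem of Loeser \cite{Lo}, completed for part (c) by G.~Blanco \cite{Bl}. M.~Saito \cite{Sa} proved (c) for certain cones over projective hypersurfaces with isolated singularities.

In this note we prove (c) for a class that contains both arrangements and plane curves. We say that $f\in\bC[t,x_1,\ldots,x_n]$ {\it defines a family of hyperplane arrangements} if, for every $t_0\in\bC$, the polynomial $f(t_0,x)$ is a product of polynomials of degree at most one. The hyperplane $H=\{t=0\}$ is {\it transversal} to $f$ if $\mult_p(f|_H)=\mult_p(f)$ for all $p\in H$ near the origin. Our main result is the following.

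\begin{thm}\label{thmMain}
Let $f\in\bC[t,x_1,\ldots,x_n]$ define a family of hyperplane arrangements, not necessarily reduced. Suppose that $H$ is transversal to $f$, or that $H\subseteq f^{-1}(0)$. Then $b_{f,0}(s)\cdot Z_{top,f}(s)$ is a polynomial. Hence all three parts of Conjecture~\ref{conjMon} hold for $f$.
\end{thm}

The theorem applies to every product of polynomials of the following kinds:
\begin{enumerate}
\item[(i)] $c_0(t)+c_1(t)x_1+\cdots+c_n(t)x_n$, with arbitrary $c_j\in\bC[t]$;
\item[(ii)] $g(t,\lambda(x))$, where $\lambda$ is a linear form and $g$ defines a plane curve that is not tangent to $t=0$ at the origin;
\item[(iii)] $\prod_{u^N=t}\big(c_0(u)+c_1(u)x_1+\cdots+c_n(u)x_n\big)$, with $c_j\in\bC+u^N\bC[u]$.
\end{enumerate}
Constant coefficients in (i) give all arrangements, and (ii) gives all plane curves after a linear change of coordinates. There is also a version in several variables $s_1,\ldots,s_r$, see Theorem~\ref{thmMulti}.

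For a single arrangement, every candidate pole on the resolution used in \cite{BMT} is a root of $b_f(s)$. For a family one also has to explain why some candidates cancel. We do so by writing $Z_{top,f}(s)$ in terms of the sums in the next theorem, which holds for every $f$.

\begin{thm}\label{thmSkIntro}
Let $f\in\bC[z_1,\ldots,z_d]$ be non-constant, let $0\ne h\in\bC[z][1/f]$, and let $m\ge1$. Suppose that $m(k_i+1)+\ord_{E_i}(h)\ge0$ for all divisors $E_i$ on a log resolution of $f$ and $h$. Let $D$ run over the strata of maximal codimension formed by the $E_i$ for which equality holds. Then there are numbers $c_D>0$, given by integrals of residues, such that
$$
b_f(s)\cdot\sum_Dc_D\prod_{E_i\supseteq D}\frac{1}{a_is+k_i+1}
$$
is a polynomial.
\end{thm}

When $h$ is a power of $f$, this is the known lower bound for the multiplicity of the root given by the log canonical threshold, see \cite{DLY}. The proof uses twisted logarithmic complexes as in \cite{ESV}, and the regularization of logarithmic forms familiar from \cite{CM}. The use of a vanishing theorem to show that the class of $f^s$ survives on a resolution is taken from \cite{Wu}.

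We expect Theorem~\ref{thmMain} to hold without the assumption on $H$, but we have not proved this; Remark~\ref{remTangent} shows what goes wrong. We make no claim about $p$-adic or motivic zeta functions. Section 2 proves Theorem~\ref{thmSkIntro}, Section 3 proves Theorem~\ref{thmMain}, and the last section contains examples.

\section{Proof of Theorem \ref{thmSkIntro}}

We first recall some facts from \cite{JM,MN,BJ}. A {\it valuation on} a smooth variety $V$ means a quasi-monomial valuation of $\bC(V)$ that has a center on $V$. A nonzero rational $m$-canonical form $\Omega$ has a log discrepancy function $A_\Omega$ on valuations. It satisfies $A_\Omega(\ord_E)=1+\ord_E(\Omega)/m$ and $A_{h\Omega}(v)=A_\Omega(v)+v(h)/m$. If $y_1,\ldots,y_d$ are \'etale coordinates near the center of $v$ on a smooth birational model, and $\Omega=dy_1\wedge\cdots\wedge dy_d/(y_1\cdots y_k)$, then $A_\Omega(v)\ge0$. Equality holds if and only if $v$ is monomial in $y_1,\ldots,y_k$.

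We call $\Omega$ {\it logarithmic} if $A_\Omega\ge0$ on all valuations on $V$. Its {\it skeleton} is then $\Sk(\Omega)=\{v\mid A_\Omega(v)=0\}$. Nonzero sums and tensor products of logarithmic forms are logarithmic, and
$$
\Sk(\Omega\,\Omega')=\Sk(\Omega)\cap\Sk(\Omega'),\qquad \Sk(\Omega+\Omega')\subseteq\Sk(\Omega)\cup\Sk(\Omega').
$$
A nonzero top form that is a wedge product of regular forms and forms $dg/g$ is logarithmic.

On a log resolution, $\Sk(\Omega)$ is the union of the cones $\sigma_D\cong\bR_{\ge0}^{{\rm codim}\,D}$ of monomial valuations along the strata $D$ formed by the divisors with $A_\Omega=0$. Let $k=\dim\Sk(\Omega)$. For a stratum $D$ of codimension $k$ and a regular function $g$, put
$$
c_D=\int_D|\Res_D\Omega|^{2/m}\,|g|^{-1}.
$$
Let $\mu$ be the sum of the Lebesgue measures on these $\sigma_D$, weighted by the $c_D$. This is a variant of the measure of S.~Boucksom and M.~Jonsson \cite{BJ}.

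\begin{rem}\label{remMeasure}
If $v\in\sigma_D$ has rationally independent weights, then $\bC(D)$ is the residue field of $v$, and the lattice of $\sigma_D$ is dual to the value group of $v$. Up to sign, $\Res_D\Omega$ depends only on $v$ and on the leading term of $\Omega$ at $v$. So the density of $\mu$ at $v$ can be computed in any coordinates in which $v$ is monomial.
\end{rem}

We need Theorem~\ref{thmSkIntro} in a slightly more general form. Let $X$ be a smooth affine variety with \'etale coordinates $z_1,\ldots,z_d$. Let $0\ne f\in\cO(X)$, and suppose that (\ref{eqB}) holds on $X$ for some $b(s)$. Let $V\ra X$ be finite and surjective, where $V$ and the support of the ramification divisor are smooth. We write $dz$ for the pull-back of $dz_1\wedge\cdots\wedge dz_d$, and put
$$
A=A_{dz},\qquad \alpha(v)=A(v)+s\cdot v(f).
$$
Integrals of $e^{-\alpha}$ over cones are taken for real $s>0$, and then viewed as rational functions of $s$. For instance, $\int_{\sigma_D}e^{-\alpha}=\prod_{E\supseteq D}\alpha(\ord_E)^{-1}$.

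\begin{thm}\label{thmSk}
Let $\Omega=h\,(dz)^m$ be logarithmic on $V$, with $h\in\cO(V)[1/f]$. Then there is $g\in\cO(X)$ such that $0<c_D<\infty$ for all $D$, and
$b(s)\int_{\Sk(\Omega)}e^{-\alpha}\,d\mu$ is a polynomial.
\end{thm}

\begin{proof}
We may assume $k>0$. The poles of the integral are rational. So we fix $c\in\bQ$, and show that the product lies in the local ring $R=\bC[s]_{(s-c)}$.

\medskip\noindent{\it Step 1: a cyclic cover.}
Embed $X$ as a closed subset of $\bC^M$. Choose a smooth projective model $Y_0$ of $V$, mapping to $\bP^M$, in which the inverse image of $X$ is proper over $V$. We require that the divisors of $f$, $h$, $dz$ and the divisor at infinity have simple normal crossings together. Here and below, resolutions are chosen to be isomorphisms where the crossings are already simple normal, see \cite{Sz}.

Let $g=g_0$ be a general polynomial of large degree on $\bC^M$. Its zero divisor on $Y_0$ is smooth and transversal to all strata. The form $h^{1/m}g^{-1/2}dz$ has positive log discrepancy along this divisor and along all divisors at infinity. Hence $0<c_D<\infty$.

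Let $g_1,\ldots,g_M$ be the coordinates of $\bC^M$, translated by general constants. Let $U$ be the \'etale cover of $\{fhg_0\cdots g_M\ne0\}\subseteq V\smallsetminus f^{-1}(0)$ given by $r^{2m}=h^2g^{-m}$. It is smooth and affine. Let $Y$ be a log resolution of the normalization of $Y_0$ in $U$, and let $\Delta=Y\smallsetminus U$.

The form $\omega=r\,dz$ has at most simple poles on $Y$. Let $\Delta_0\subseteq\Delta$ be its polar divisor. At the generic point of a stratum formed by divisors with $A_\Omega=0$, the orders of $h$ are divisible by $m$, so $Y\ra Y_0$ is \'etale over this point. The strata of $\Delta_0$ are exactly the subvarieties lying over such strata. It is therefore enough to show that
\begin{equation}\label{eqGoal}
b(s)\sum_D\frac1{\alpha_D}\int_D|\Res_D\omega|^2\in R,
\end{equation}
where $D$ now runs over the codimension $k$ strata of $\Delta_0$, and $\alpha_D=\prod_{E\supseteq D}\alpha(\ord_E)$.

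\medskip\noindent{\it Step 2: the functional equation.}
Choose $\kappa_0,\ldots,\kappa_M\in\bC$ that are linearly independent over $\bQ$ together with $1$. Put
$$
\vartheta=s\frac{df}{f}+\sum_j\kappa_j\frac{dg_j}{g_j}-\frac{dr}{r},\qquad
\cC=\big(\Omega_Y^\bullet(\log\Delta)(-\Delta)\otimes R,\ \nabla=d+\vartheta\wedge\big).
$$
For a component $E=\{y=0\}$ of $\Delta$, contraction with $y\partial_y$ is a well-defined operator $\iota_E$ after restriction to $E$. For a divisor $\Theta$ supported on $\Delta$, Cartan's formula gives
\begin{equation}\label{eqCartan}
\iota_E\nabla+\nabla\iota_E=\Res_E\vartheta-\mult_E\Theta\qquad\hbox{on }\ \Omega_Y^\bullet(\log\Delta)(\Theta)|_E\otimes R.
\end{equation}

Let $\Delta'$ be the union of the components along which some $g_j$ has a zero or a pole. The other components are centered on $V$. Let $\Delta''$ be the union of those among them along which $f$ vanishes. The remaining ones lie over $\{h=0,\,f\neq0\}$, so $r$ vanishes along them. In particular $\Delta_0\subseteq\Delta''$.

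The right side of (\ref{eqCartan}) is a unit of $R$ if $E\subseteq\Delta'$, and it is nonzero if $E\subseteq\Delta''$. So $\cC\ra\cC(*\Delta')$ is a quasi-isomorphism, and $\cC\ra\cC(*\Delta'*\Delta'')$ becomes one over $\bC(s)$. Thus $\omega$ defines a class $[\omega]\in\bH^d(\cC)\otimes_R\bC(s)$.

Multiply (\ref{eqB}) by $\prod g_j^{\kappa_j}\,dz$ and integrate by parts. The result can be written as
$$
b(s)\,\omega=af\omega+\nabla(r\eta).
$$
Here $a\in\cO(X)[s,1/g_0\cdots g_M]$, and $\eta$ is a $(d-1)$-form with coefficients in $\cO(X)[s,1/fg_0\cdots g_M]$. Now $r\eta$ is a section of $\cC(*\Delta'*\Delta'')$, and $af\omega$ is a section of $\cC(*\Delta')$. Hence $b(s)[\omega]$ comes from $\bH^d(\cC)$.

\medskip\noindent{\it Step 3: a cocycle for $[\omega]$.}
Let $E_i$ be the components of $\Delta_0$, and let $E_I=\bigcap_{i\in I}E_i$. We have an exact sequence of complexes
$$
0\ra\cC\ra\cC(\Delta_0)\ra\bigoplus_{|I|=1}\cC(\Delta_0)|_{E_I}\ra\cdots\ra\bigoplus_{|I|=k}\cC(\Delta_0)|_{E_I}\ra0.
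$$
Since $\omega$ has a simple pole along $E_i$, we have $\Res_{E_i}\vartheta=\alpha(\ord_{E_i})=:\alpha_i$. For $I=\{i_1<\cdots<i_j\}$ put
$$
\omega_I=\frac{\iota_{E_{i_1}}\cdots\,\iota_{E_{i_j}}\omega}{\alpha_{i_1}\cdots\alpha_{i_j}}\Big|_{E_I}.
$$
By (\ref{eqCartan}), $\nabla\omega_I=\sum_l(-1)^{l-1}\omega_{I\smallsetminus i_l}|_{E_I}$. So the $\omega_I$, with signs depending only on $|I|$, form a cocycle that represents $[\omega]$. It involves only forms of degree at least $d-k$. Hence $[\omega]$ comes from the subcomplex $\cC^{\ge d-k}$, and its image in $H^k(Y,\cC^{d-k})\otimes_R\bC(s)$ is, up to sign,
\begin{equation}\label{eqLeading}
\sum_D\alpha_D^{-1}\,\delta(\Res_D\omega).
\end{equation}
Here $\delta$ is the iterated connecting map of the sequence above.

Since $U$ is affine, \cite{De} gives
$$
H^q(Y,\Omega^p_Y(\log\Delta)(-\Delta))=\Gr_F^pH_c^{p+q}(U,\bC)=0\qquad\hbox{for }p+q<d.
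$$
By induction on $p$, it follows that $\bH^{d-1}(\cC/\cC^{\ge p})=0$, and that $\bH^d(\cC/\cC^{\ge p})$ is torsion-free over $R$. So $\bH^d(\cC^{\ge d-k})\ra\bH^d(\cC)$ is injective with torsion-free cokernel. By Step 2, the product of $b(s)$ with (\ref{eqLeading}) therefore lies in $H^k(Y,\cC^{d-k})$.

\medskip\noindent{\it Step 4: pairing with $\overline\omega$.}
Map this element to
$$
H^k(Y,\Omega_Y^{d-k}(\log\Delta_0)(-\Delta_0))\otimes R=\Gr_F^{d-k}H_c^d(Y\smallsetminus\Delta_0,\bC)\otimes R.
$$
There $\delta$ is induced by the morphism of mixed Hodge structures
$$
\delta:\bigoplus_DH^{d-k}(D,\bC)\ra H^d_c(Y\smallsetminus\Delta_0,\bC),
$$
which is dual to the iterated residue. By strictness, its image meets $F^{d-k+1}$ only in $0$. Hence $\delta\big(\bigoplus H^0(D,\Omega_D^{d-k})\big)$ injects into $\Gr_F^{d-k}$. So the product of $b(s)$ with (\ref{eqLeading}) lies in $H^d_c(Y\smallsetminus\Delta_0,\bC)\otimes R$. Pairing it with the class of $\overline\omega$ in $H^d(Y\smallsetminus\Delta_0,\bC)$ gives (\ref{eqGoal}).
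\end{proof}

Theorem~\ref{thmSkIntro} is the case $V=X=\bC^d$. We also record the following consequence.

\begin{cor}\label{corFace}
In the setting of Theorem~\ref{thmSk}, suppose that $A(v)+c\cdot v(f)=0$ for all $v\in\Sk(\Omega)$. Then $(s-c)^{\dim\Sk(\Omega)}$ divides $b(s)$.
\end{cor}

\begin{proof}
On the skeleton $\alpha=(s-c)v(f)$, so the integral is a positive multiple of $(s-c)^{-k}$.
\end{proof}

\section{Proof of Theorem \ref{thmMain}}

Being a product of polynomials of degree at most one is a closed condition. So $f$ splits into such factors over the field of Puiseux series in $t$. For a suitable $N$ and $u^N=t$, we can write
$$
f=({\rm unit\ at\ }0)\cdot t^{m_0}\prod_{i\in\Lambda}\ell_i(u,x)^{m_i}.
$$
The $\ell_i\in\bC[[u]][x]$ are distinct, they have degree one in $x$, and each $\ell_i(0,x)$ is a nonzero linear form. We scale $\ell_i$ so that the first variable occurring in $\ell_i(0,x)$ has coefficient $1$ in $\ell_i$. The group $G$ of $N$-th roots of unity acts on $u$ and permutes the $\ell_i$. We write $\ord_t=\frac1N\ord_u$.

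\begin{lem}\label{lemTransversal}
If $H$ is transversal to $f$, then $\ord_t(\ell_i-\ell_i(0,x))\ge1$ and $\ord_t(\gamma\ell_i-\ell_i)>1$ for all $i\in\Lambda$ and $\gamma\in G$.
\end{lem}

\begin{proof}
Let $p$ be a point of $\{\ell_i(0,x)=0\}\subset H$ near $0$. Give $u$ the weight $1/N$, and the coordinates of $x-p$ the weight $1$. The weighted order of $f$ is $\mult_p(f)$, and that of each $\ell_j$ is at most $\mult_p\ell_j(0,x)$. Transversality forces equality, so $\ord_t\ell_i(u,p)\ge1$.

The difference $\ell_i-\ell_i(0,x)$ does not involve the distinguished variable, and the other variables are coordinates on $\{\ell_i(0,x)=0\}$. This gives the first assertion. The second follows since $G$ fixes $t$.
\end{proof}

Let $B$ be a smooth affine curve whose function field is generated by $u$ and the coefficients of the $\ell_i$, and which contains the point $o$ given by $\ord_u$. After shrinking $B$, we may assume the following: $G$ acts on $B$; the coefficients are regular; $u$ is an \'etale coordinate vanishing only at $o$; and every nonzero minor of the matrix of coefficients is invertible away from $o$.

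Then $t,x_1,\ldots,x_n$ are \'etale coordinates on $(B/G)\times\bC^n$. Let $X$ be a small affine neighborhood of the origin in this variety, and let $V\subseteq B\times\bC^n$ be its inverse image. We may assume that the unit above is invertible on $V$, and that (\ref{eqB}) holds on $X$ with $b=b_{f,0}$. We are now in the setting of Section 2, with $dz=dt\wedge dx$. Put
$$
\cM=b_{f,0}(s)^{-1}\bC[s].
$$
We have to show that $Z_{top,f}\in\cM$.

Let $\cL$ be the set of logarithmic forms $h\,(dt\wedge dx)^m$ on $V$ with $h\in\cO(V)[1/tf]$. The {\it order} of such a form is $1+\ord_t(h)/m$. Theorem~\ref{thmSk} applies to every form in $\cL$ of order at least $1$. If $m_0>0$, it applies to every form in $\cL$.

\begin{subs}{\bf Cones of valuations.}
For $J\subseteq\Lambda$, consider the minors of size $|J|$ of the matrix of coefficients of $(\ell_i)_{i\in J}$. Let $p_J$ be the least $\ord_t$ of a minor not involving the column of constant terms. Let $p'_J$ be the least $\ord_t$ of a minor involving that column. We put $p_\emptyset=0$ and $p'_\emptyset=\infty$.

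Suppose that $p_J<\infty$. Choose a minor computing $p_J$, and let $x_K$ be the variables that it does not involve. Put
$$
\Omega_J=\frac{t^{p_J}\,dt\wedge dx}{t\prod_{i\in J}\ell_i}=({\rm unit})\cdot\frac{du}u\wedge\bigwedge_{i\in J}\frac{d\ell_i}{\ell_i}\wedge dx_K,\qquad y_i=\frac{\ell_i}{t^{\,p_J-p_{J\smallsetminus i}}}.
$$
Thus $\Omega_J\in\cL$ has order $p_J$, and $y_i\Omega_J=\Omega_{J\smallsetminus i}$. By Cramer's rule, each $x_a$ has the form
\begin{equation}\label{eqCramer}
x_a=x_a^0(u)+(\hbox{an $\cO(B)$-linear combination of the $y_i$ and $x_K$}).
\end{equation}
We call $J$ {\it admissible} if $p_J<p'_J$, or equivalently, if all the $x_a^0$ vanish at $o$.

For admissible $J$, let $\sigma_J$ be the cone of valuations that are monomial in $u$ and the $y_i$, with respect to the coordinates $(u,y_J,x_K)$. By (\ref{eqCramer}), they have centers on $V$ whose closures contain the origin. We use the coordinates $w=v(t)$ and $\xi_i=v(\ell_i)$, for $i\in J$, and write $\xi_J=\sum_{i\in J}\xi_i$. Then
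$$
\sigma_J=\{w\ge0,\ \xi_i\ge(p_J-p_{J\smallsetminus i})w\},\qquad A=w+\xi_J-p_Jw\ \hbox{ on }\sigma_J.
$$
We have $\Sk(\Omega_J)=\sigma_J$. Indeed, a valuation in the skeleton is monomial in $u$ and the $\ell_i$, and it has $v(y_i)\ge0$ because $y_i\Omega_J$ is logarithmic. If $J$ is not admissible, we put $\sigma_J=\emptyset$.

Every $\ell_j$ is uniquely a sum of {\it terms} $c_{ji}(u)\ell_i$, for $i\in J$, and of one more term that depends only on $u$ and $x_K$. On $\sigma_J$ the valuation of each nonzero term is linear, and $v(\ell_j)$ is the least of these values. The {\it cells} of $\sigma_J$ are the cones of the fan formed by the common domains of linearity of the functions $v(\ell_j)$. For $v\in\sigma_J$, let $\tau(v)$ be the cell containing $v$ in its relative interior. These cones are a local version of the cone over a tropical linear space \cite{Sp}.
\end{subs}

\begin{lem}\label{lemCells}
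Every cell is the skeleton of a form in $\cL$. If $v\in\sigma_J$ lies in $\Sk(\Omega)$ with $\Omega\in\cL$, then $\tau(v)\subseteq\Sk(\Omega)$. In particular, $\tau(v)$ does not depend on $J$, and the stabilizer of $v$ in $G$ acts linearly on $\tau(v)$.
\end{lem}

\begin{proof}
If $T$ is a nonzero term of $\ell_j$, then $(T/\ell_j)\Omega_J\in\cL$. For $T=c_{ji}\ell_i$, this form is obtained from $\Omega_J$ by replacing $d\ell_i/\ell_i$ with $d\ell_j/\ell_j$. The case of the remaining term follows by subtraction.

A cell is cut out in $\sigma_J$ by equations $v(T/\ell_j)=0$, $v(u)=0$ and $v(y_i)=0$. So it is the skeleton of the product of $\Omega_J$ with the corresponding forms $(T/\ell_j)\Omega_J$, $u\Omega_J$ and $y_i\Omega_J$.

On $\tau(v)$, the function $A$ and the valuation of $tf$ are linear, while the valuation of a regular function is concave. Hence $A_\Omega$ is concave and nonnegative on $\tau(v)$. If it vanishes at the interior point $v$, it vanishes identically. Thus $\tau(v)$ is the smallest skeleton of a form in $\cL$ that contains $v$. Finally, $G$ preserves $\cL$, and the valuations of all the $\ell_j$ are linear on $\tau(v)$.
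\end{proof}

Let $\Gamma$ be a subgroup of $G$. For an orbit $O$ of $\Gamma$ in $\Lambda$, put $m_O=\sum_{i\in O}m_i$. For a $\Gamma$-stable subset $S\subseteq\Lambda$, let $\Sigma_S^\Gamma$ be the set of $\Gamma$-fixed valuations in $\bigcup_{\Gamma J=S}\sigma_J$. It is a finite union of cones $\tau(v)^\Gamma$. We give it the measure $dw\prod_{O\subseteq S}d\xi_O$, where $\xi_O=v(\ell_i)$ for $i\in O$, and we define
$$
Z^\Gamma(s)=\sum_S\ \prod_{O\subseteq S}(-m_Os)\int_{\Sigma_S^\Gamma}e^{-\alpha}.
$$
The average over pairs in the next formula is of the kind familiar from orbifold Euler numbers \cite{Ba}. The assumption on $H$ is not needed here.

\begin{prop}\label{propFormula}
We have $\displaystyle Z_{top,f}(s)=\frac1{N^2}\sum_{\gamma,\gamma'\in G}Z^{\langle\gamma,\gamma'\rangle}(s)$.
\end{prop}

\begin{proof}
{\it Step 1: polydiscs.}
Consider a valued extension of $\bC((u))$ in which $t$ has valuation $w>0$. Given $\delta$ and $\xi_i$ in its value group, let $Q_S(\delta)$ be the set of points $x$ with $\ord x_a\ge\delta$ for all $a$, and $\ord\ell_i(u,x)\ge\xi_i$ for all $i\in S$. By the theory of elementary divisors, $Q_S(\delta)$ is non-empty if and only if
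\begin{equation}\label{eqNonempty}
\max_{J\subseteq S}\big(\xi_J-p'_Jw-(|J|-1)\delta\big)\le\max_{J\subseteq S}\big(\xi_J-p_Jw-|J|\delta\big).
\end{equation}
In that case it is a translate of a lattice, whose colength in $Q_\emptyset(\delta)$ is the right side of (\ref{eqNonempty}). Here colength means the valuation of the determinant. Put
$$
\nu_S=\max_{J\subseteq S}(\xi_J-p_Jw).
$$

Below, $\xi$ is always constant on the orbits of a subgroup $\Gamma$. We call $(w,\xi)$ {\it general} if distinct linear functions of $(w,\xi_O)$ among the $\xi_J-p_Jw$ and $\xi_J-p_J'w$ take distinct values there. For general $(w,\xi)$, the validity of (\ref{eqNonempty}) is the same for all small $\delta>0$, locally uniformly in $(w,\xi)$. We put $\varepsilon_S=1$ if it holds, and $\varepsilon_S=0$ otherwise.

\medskip\noindent{\it Step 2: arcs.}
Fix real numbers $s>0$ and $q>1$. We measure cylinders in the space $(\eps\,\bC[[\eps]])^{n+1}$ of arcs at the origin by the virtual Poincar\'e polynomial. It is evaluated so that the affine line counts as $q$, and the total mass is normalized to be $1$. By \cite{DL2}, the integral $\int q^{-s\ord f}$ is obtained from (\ref{eqZeta}) by replacing each fraction with $(q-1)/(q^{a_is+k_i+1}-1)$. So it tends to $Z_{top,f}(s)$ as $q\ra1$.

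The arcs with $\ord t=w$ form the quotient, by a free action of $G$, of the space of pairs $(u,x)$ with $u\in\eps^{w/N}\bC[[\eps]]^\times$. The measure on the quotient is the average over $\gamma\in G$ of the measures $\mu_\gamma$ obtained by taking traces of $\gamma$ in place of dimensions.

Fix $\gamma$, and let $\gamma'=\exp(2\pi iw/N)$ and $\Gamma=\langle\gamma,\gamma'\rangle$. The vector $(\ord\ell_i)_i$ is always $\gamma'$-invariant, by Galois theory. The locus where it is not $\gamma$-invariant splits into pieces which $\gamma$ permutes without fixing any, so it does not contribute to $\mu_\gamma$. We may therefore replace $\ord\ell_i$ by its minimum $\ord_O$ over the $\Gamma$-orbit $O$ of $i$.

Let $\xi_O\in\frac1N\bZ_{>0}$ be independent geometric random variables, with ${\rm Prob}(\xi_O>a)=q^{-m_Osa}$. Write ${\mathbf E}$ for the expectation. Then
$$
\prod_Oq^{-m_Os\ord_O}={\mathbf E}\prod_O\big(1-{\mathbf 1}_{\ord_O\ge\xi_O}\big)={\mathbf E}\sum_S(-1)^{|S/\Gamma|}\,{\mathbf 1}_{x\in Q_S(1)},
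$$
where $Q_S(1)$ is taken over $\bC((\eps^{1/N}))$.

The set $Q_S(1)$ is Galois stable. If it is non-empty, averaging shows that it has points over $\bC((\eps))$. These form an affine space whose codimension differs from $\nu_S$ by a bounded amount. The codimension does not depend on $u$, as one sees by reparametrizing the arc. We get an affine bundle over the space of $u$, and $\gamma$ acts trivially on its cohomology. So its measure is $(q-1)q^{-w-\nu_S+O(1)}$, which is at most $(q-1)q^{-w}$. In particular, all the sums involved converge absolutely.

Now rescale $(w,\xi)$ by $\log q$, and let $q\ra1$. Each class of $w$ modulo $N$ has density $1/N$. By dominated convergence, we obtain the asserted formula with $Z^\Gamma$ replaced by
\begin{equation}\label{eqExpect}
\int_0^\infty e^{-(1+m_0s)w}\ {\mathbf E}\sum_S(-1)^{|S/\Gamma|}\varepsilon_S\,e^{-\nu_S}\,dw.
\end{equation}
Here $\xi_O$ now has density $m_Os\,e^{-m_Os\xi_O}$ on $\bR_{>0}$.

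\medskip\noindent{\it Step 3: regrouping.}
Fix a general $(w,\xi)$, and work over a field with value group $\bR$. Group the sets $S$ with $\varepsilon_S=1$ according to the polydisc $Q=Q_S(0)$. Among the sets giving the same $Q$ there is a largest one, say $S_1$. By generality, all $J$ computing $\nu_{S_1}$ meet the same orbits. Let $S_0$ be the union of these orbits. Comparing colengths, we see that $Q_S(0)=Q$ if and only if $S_0\subseteq S\subseteq S_1$.

The terms of the group therefore cancel unless $S_0=S_1$. What remains are the sets $S$ such that
\begin{enumerate}
\item[(1)] $\varepsilon_S=1$, and $\nu_S$ is computed by some $J$ with $\Gamma J=S$;
\item[(2)] $\xi_O>\min_{i\in O}\min_{Q}\ord\ell_i$ for each orbit $O\not\subseteq S$.
\end{enumerate}

Assume (1). Then $Q=Q_J(0)$, and $\xi_i>(p_J-p_{J\smallsetminus i})w$ for $i\in J$. Evaluating (\ref{eqCramer}) at a point of $Q_S(\delta)$ shows that $J$ is admissible. The valuation $v\in\sigma_J$ with coordinates $(w,\xi)$ is the Gauss valuation of $Q$. It is the least valuation with $v(t)=w$, $v(x_a)\ge0$ and $v(\ell_i)\ge\xi_i$ for $i\in S$, so it is fixed by $\Gamma$.

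Conversely, let $v\in\sigma_J$ be fixed by $\Gamma$, and let $S=\Gamma J$. For the coordinates of $v$, the set $Q_S(0)=Q_J(0)$ has colength $\xi_J-p_Jw$ and contains the point $x^0$. So (1) holds.

Thus, up to measure zero, the region (1) is identified with $\Sigma_S^\Gamma$. On it $w+\nu_S=A(v)$, and (2) has probability $\prod_{i\notin S}e^{-m_is\,v(\ell_i)}$. Hence (\ref{eqExpect}) equals $Z^\Gamma(s)$.
\end{proof}

We will show that every $Z^\Gamma$ lies in $\cM$. Call a valuation {\it deep} if it lies in the skeleton of a form in $\cL$ of order greater than $1$. When $m_0>0$, we call all valuations deep. By Lemma~\ref{lemCells}, the deep points of $\sigma_J$ form a union of cells.

\begin{lem}\label{lemDeep}
Let $v\in\sigma_J$ be deep and fixed by $\Gamma$. Then the integral of $e^{-\alpha}$ over the cone $\tau(v)^\Gamma$, for a Lebesgue measure on its span, lies in $\cM$.
\end{lem}

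\begin{proof}
Suppose that the integral has a pole of order $k>0$ at $c$, and let $\alpha_c$ be the value of $\alpha$ at $s=c$. Let $\rho$ be a face of $\tau(v)^\Gamma$, and let $e$ be a vector in its span. By Stokes' formula, $\alpha(e)\int_\rho e^{-\alpha}$ is a linear combination, with constant coefficients, of the integrals over the facets of $\rho$. Unless $\alpha_c$ vanishes on $\rho$, we can choose $e$ with $\alpha_c(e)\ne0$. By descending induction, $\alpha_c$ vanishes on some face $\rho$ of dimension at least $k$.

Let $v'$ be in the relative interior of $\rho$, and let $\tau'=\tau(v')$. This is a $\Gamma$-stable face of $\tau(v)$, and $\rho=\tau'^{\,\Gamma}$. Since $\alpha_c$ is linear and $\Gamma$-invariant, averaging over $\Gamma$ shows that it vanishes on all of $\tau'$.

By Lemma~\ref{lemCells}, $\tau'=\Sk(\Omega)$ for some $\Omega\in\cL$. If $m_0=0$, multiply $\Omega$ by a large power of a form of order greater than $1$ whose skeleton contains $\tau(v)$. This keeps the skeleton and makes the order at least $1$. Corollary~\ref{corFace} now shows that $(s-c)^k$ divides $b_{f,0}(s)$.
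\end{proof}

\begin{lem}\label{lemTwisted}
If $H$ is transversal to $f$, then $Z^\Gamma-Z^{\{1\}}\in\cM$ for every $\Gamma$.
\end{lem}

\begin{proof}
By Lemma~\ref{lemDeep}, it is enough to show that the valuations which are not deep contribute equally to both functions. Let $v\in\sigma_J$ be such a valuation. Then $p_J\le1$.

Let $i\in J$, let $\ell'=\gamma\ell_i\ne\ell_i$ with $\gamma\in G$, and let $c\,\ell_i$ be the corresponding term of $\ell'$. By Lemma~\ref{lemTransversal} and Cramer's rule,
$$
\ord_t(c-1)>1-p_J\ge0.
$$
So $c$ is a unit at $o$. In particular $\ell'$ is not indexed by $J$, and $J$ meets each orbit at most once.

Moreover, $\ord_t(\ell'-c\,\ell_i)>1-p_J$. So the form $(1-c\,\ell_i/\ell')\Omega_J\in\cL$ has order greater than $1$, and $v$ is not in its skeleton. This means that $v(\ell'-c\,\ell_i)>v(\ell')$. We conclude that
$$
v(\gamma\ell_i)=v(\ell_i)\qquad\hbox{for all }i\in J\hbox{ and }\gamma\in G.
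$$
Hence $\gamma v$ lies in $\Sk(\Omega_J)=\sigma_J$ and has the same coordinates as $v$. Thus $G$ fixes $v$.

Let $J'$ be obtained from $J$ by replacing elements with conjugates. The minors change by terms with $\ord_t>1$, so $J'$ is admissible and $p_{J'}=p_J$. Therefore $v\in\Sk(\Omega_{J'})=\sigma_{J'}$.

It follows that, away from the deep valuations, $\Sigma_S^\Gamma$ coincides with $\sigma_J$ for each set $J$ of representatives of the orbits in $S$. The sum of $\prod_{i\in J}m_i$ over these $J$ is $\prod_{O\subseteq S}m_O$, which proves the claim.
\end{proof}

\begin{lem}\label{lemUntwisted}
If $H$ is transversal to $f$, then $Z^{\{1\}}\in\cM$.
\end{lem}

\begin{proof}
We have
$$
Z^{\{1\}}=\sum_J\prod_{i\in J}(-m_is)\int_{\sigma_J}e^{-\alpha}.
$$
By Lemma~\ref{lemTransversal}, every minor has $\ord_t$ either zero or at least $1$. If $p_J\ge1$, then $\int_{\sigma_J}e^{-\alpha}\in\cM$, by Theorem~\ref{thmSk} for $\Omega_J$ and Remark~\ref{remMeasure}.

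If $p_J=0$, then $\sigma_J$ is the whole orthant. Integrating $\partial_w(e^{-\alpha})$ over it gives
$$
\int_{\sigma_J}e^{-\alpha}=\int_{\sigma_J\cap\{w=0\}}e^{-\alpha}-\sum_{j\notin J}m_js\int_{\sigma_J}\frac{\partial v(\ell_j)}{\partial w}\,e^{-\alpha}.
$$
The first integral on the right lies in $\cM$, since its domain is the skeleton of $t\,\Omega_J$. We collect the other terms according to $C=J\cup\{j\}$. For fixed $C$, they all have the coefficient $\prod_{i\in C}(-m_is)$ in $Z^{\{1\}}$.

If the linear forms $\ell_i(0,x)$, for $i\in C$, are independent, then $v(\ell_j)=0$ on $\sigma_J$. Otherwise they satisfy exactly one relation. Let $C_0$ be its support, so that $p_{C\smallsetminus j}=0$ precisely for $j\in C_0$. It remains to show that
\begin{equation}\label{eqCircuit}
\sum_{j\in C_0}\int_{\sigma_{C\smallsetminus j}}\frac{\partial v(\ell_j)}{\partial w}\,e^{-\alpha}\in\cM.
\end{equation}

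Let $W\subseteq H$ be the common zero set of these linear forms. Choose $K$ so that the $x_K$ are coordinates on $W$. This choice is valid for all the sets $C\smallsetminus j$ with $j\in C_0$. Cramer's rule gives a relation
$$
\sum_{i\in C\cup\{*\}}T_i=0.
$$
Here $T_i=c_i(u)\ell_i$ for $i\in C$, with $c_i$ the signed minors not involving $x_K$, and $T_*$ depends only on $u$ and $x_K$. Let $e_i=\ord_tT_i$. Then $e_i=0$ for $i\in C_0$, and $e_i\ge1$ for all other $i$, including $i=*$. From now on we omit the indices with $T_i=0$.

Put $\beta_i=T_i\,dt\wedge dx/(t\prod_{l\in C}\ell_l)$. For $i\in C$ we have
\begin{equation}\label{eqBeta}
\beta_i=\pm\frac{dt}t\wedge\bigwedge_{l\in C\smallsetminus i}\frac{d\ell_l}{\ell_l}\wedge dx_K.
\end{equation}
Since the sum of all the $\beta_i$ is zero, each of them lies in $\cL$. The order of $\beta_i$ is $e_i$.

Let $j\in C_0$, and let $v\in\sigma_{C\smallsetminus j}=\Sk(\beta_j)$ have rationally independent coordinates. Then $v(T_j)=\min_{i\ne j}v(T_i)$, and the minimum is attained at a single index $i$. Let $\rho_{ij}\subseteq\sigma_{C\smallsetminus j}$ be the full-dimensional cone where it is attained at $i$. On this cone $\partial v(\ell_j)/\partial w=e_i$. So the sum in (\ref{eqCircuit}) equals
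$$
\sum_{i\notin C_0}e_i\sum_{j\in C_0}\int_{\rho_{ij}}e^{-\alpha}.
$$

Fix $i\notin C_0$, and put
$$
\beta=\sum_{j\in C_0}\beta_j=-\sum_{l\notin C_0}\beta_l.
$$
The second expression shows that $\beta$, and hence the bicanonical form $\beta\beta_i$, has order at least $1$. The first shows that $\Sk(\beta\beta_i)\subseteq\bigcup_{j\in C_0}\sigma_{C\smallsetminus j}$.

A valuation $v\in\sigma_{C\smallsetminus j}$ as above lies in $\Sk(\beta_i)$ if and only if $v\in\rho_{ij}$. In that case it lies in no other $\sigma_{C\smallsetminus j'}$ with $j'\in C_0$, and $\beta\beta_i$ has the same leading term at $v$ as $-\beta_j^2$. So, up to sets of measure zero, $\Sk(\beta\beta_i)$ is the disjoint union of the $\rho_{ij}$ for $j\in C_0$.

By (\ref{eqBeta}) and Remark~\ref{remMeasure}, the density of $\mu$ on $\rho_{ij}$ is a fixed multiple of $\int_W|dx_K|^2|g|^{-1}$. In particular, it does not depend on $j$. Theorem~\ref{thmSk} therefore gives $\sum_{j\in C_0}\int_{\rho_{ij}}e^{-\alpha}\in\cM$, and (\ref{eqCircuit}) follows.
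\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMain}]
If $H\subseteq f^{-1}(0)$, then $m_0>0$, and every $Z^\Gamma$ lies in $\cM$ by Lemma~\ref{lemDeep}. If $H$ is transversal to $f$, the same holds by Lemmas~\ref{lemTwisted} and~\ref{lemUntwisted}. We conclude by Proposition~\ref{propFormula}.
\end{proof}

\begin{subs}{\bf The multivariable case.}
Let $F=(f_1,\ldots,f_r)$ be a tuple of polynomials with product $f$. The zeta function $Z_{top,F}(s_1,\ldots,s_r)$ is defined by (\ref{eqZeta}), with $a_is$ replaced by $\sum_l\ord_{E_i}(f_l)s_l$. The {\it Bernstein-Sato ideal} $B_{F,0}$ consists of the polynomials $b(s_1,\ldots,s_r)$ that satisfy an equation $b\prod f_l^{s_l}=P\bullet\prod f_l^{s_l+1}$ near the origin.

Budur \cite{Bu} conjectured that the polar locus of $Z_{top,F}$ lies in the zero locus of the Bernstein-Sato ideal. This was proved for arrangements in \cite{DY}, and for plane curves by S.~Tan \cite{Ta}. The following result contains both cases and also accounts for the orders of the poles.
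\end{subs}

\begin{thm}\label{thmMulti}
If $f=f_1\cdots f_r$ is as in Theorem~\ref{thmMain}, then $b\cdot Z_{top,F}$ is a polynomial for every $b\in B_{F,0}$.
\end{thm}

\begin{proof}
Replace $s\cdot v(f)$ by $\sum s_lv(f_l)$ throughout, and do the same with $s\,df/f$ and $m_is$. Every possible polar hyperplane has an equation $L$ with rational coefficients and $L(0)=1$.

In the proof of Theorem~\ref{thmSk}, take $R=\bC[s_1,\ldots,s_r]_{(L)}$. Along $\Delta'$, the right side of (\ref{eqCartan}) has a rational linear part and an irrational constant term, so it is still a unit. In Corollary~\ref{corFace} and Lemma~\ref{lemDeep}, the condition that $\alpha$ vanish at $s=c$ becomes $\alpha=A\cdot L$. The rest of the argument is unchanged.
\end{proof}

\section{Examples}

We begin by recovering the known $n/d$-theorem from Section 2.

\begin{example}
Let $f=\prod\ell_i^{m_i}$ define a central, essential, indecomposable arrangement in $\bC^n$. Let $\Omega$ be the product of the forms $dx/\prod_{i\in J}\ell_i$ over all bases $J$. A valuation $v\in\Sk(\Omega)$ is monomial in every basis, and $\sum_{i\in J}v(\ell_i)=A(v)$ does not depend on $J$.

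By indecomposability, any two of the $\ell_i$ lie in a common circuit, so they can be exchanged in some basis. Hence all the $v(\ell_i)$ are equal, and $\Sk(\Omega)$ is the ray spanned by the order of vanishing at $0$. Corollary~\ref{corFace} gives $b_f(-n/\deg f)=0$, as first proved in \cite{DY,Wu}.
\end{example}

\begin{example}
The simplest instance of the cancellation in Lemma~\ref{lemUntwisted} is $f=x^a(x-t)^b$. The integrals over the two cones $\rho_{*j}$ are
$$
\frac1{((a+b)s+2)(as+1)}\qquad\hbox{and}\qquad\frac1{((a+b)s+2)(bs+1)}.
$$
In general $-2/(a+b)$ is not a root of $b_f(s)$, so neither integral lies in $\cM$. Their sum is $1/((as+1)(bs+1))$, which does.
\end{example}

\begin{example}
Let $f=\prod_{i=1}^n(x_i^2-t^3)$, so that $N=2$. For fixed $w$, the integrals in Proposition~\ref{propFormula} split into products. We get $Z^\Gamma=\int_0^\infty e^{-w}\phi_\Gamma(w)^n\,dw$, where, with $\theta=e^{-3w(2s+1)/2}$,
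$$
\phi_G=\frac{1+2s\theta}{2s+1},\qquad\phi_{\{1\}}=\phi_G-\frac{2s\theta}{s+1}.
$$
Since $Z_{top,f}=\frac14Z^{\{1\}}+\frac34Z^G$, we find
$$
Z_{top,f}(s)=\frac1{2(2s+1)^n}\sum_{k=0}^n\binom nk\frac{(2s)^k}{6ks+3k+2}\left(3+\Big(\frac{-s}{s+1}\Big)^k\right).
$$
For $n=1$ this is the familiar zeta function $(4s+5)/((s+1)(6s+5))$ of the cusp. For every $n$, there is a pole of order $n$ at $-1$, and there is a simple pole at $-\frac12-\frac1{3k}$ for each $1\le k\le n$. By Theorem~\ref{thmMain}, $b_{f,0}(s)$ is divisible by $(s+1)^n\prod_{k=1}^n(s+\frac12+\frac1{3k})$.
\end{example}

\begin{rem}\label{remTangent}
Proposition~\ref{propFormula} holds for every family of arrangements. However, when $H$ is neither transversal to $f$ nor contained in $f^{-1}(0)$, the individual functions $Z^\Gamma$ need not lie in $\cM$. For $f=x^2-t$ we have $Z^G=3/(2s+3)$, while $b_f(s)=s+1$. The pole at $-3/2$ disappears only in the average over $(\gamma,\gamma')$. To remove the assumption on $H$ by this method, one would have to control such cancellations between different subgroups $\Gamma$.
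\end{rem}

\end{document}
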